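\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,latexsym,theorem,enumerate}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{change}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
{\theorembodyfont{\normalfont}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{earlier}[theorem]{Earlier results}
\newtheorem{caveats}[theorem]{Caveats}
\newtheorem{example}[theorem]{Example}}

\newcommand{\bR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}[1]{\par\smallskip\noindent\textbf{#1:}\ }
\newcommand{\eop}{\hfill$\Box$\par\medskip}
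\newcommand{\eor}{\hfill$\Diamond$}

\begin{document}
\title{Asymptotic completeness\\ in classical $n$-body scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the break-up of $n$ classical particles into clusters under pair forces of infinite range, with no assumption on the dynamics inside the clusters. Suppose that the potentials decay faster than $r^{-1/2}$ and their attractive parts faster than $r^{-2}$, in each case by some power. We prove that the bound states of a cluster have finite phase space volume, and that, with probability tending to one, the outgoing clusters are in bound states. For exponentially decaying potentials we prove full asymptotic completeness: almost every orbit is asymptotic to a motion of non-interacting bound clusters, almost every such motion occurs, and the correspondence preserves Liouville measure.
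\end{abstract}

\tableofcontents

\section{Main results and set-up}

\subsection{Main results}

Scattering theory rests on the picture that a system of particles eventually falls apart into bound clusters, which fly away from each other and cease to interact. \emph{Asymptotic completeness} is the assertion that nothing else happens. In quantum mechanics this is a theorem \cite{SS,Gr,De2}. In classical mechanics \textsc{Hunziker} \cite{Hu} proved it in 1968, up to a null set, for forces of finite range. He observed that forces of infinite range lead to the problem of the stability of bound states. Indeed, a bound cluster may move chaotically, and an arbitrarily weak force may suffice to dissolve it.

\textsc{F\'ejoz}, \textsc{Knauf} and \textsc{Montgomery} \cite{FKM} describe the motions whose final clusters are single particles. Here we treat all channels, for any number of particles, any masses and any dimension. There are three results.
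\begin{enumerate}[1.]
\item The states of a cluster that do not disperse at positive speed, in the past or in the future, have \emph{finite total volume} (Theorem \ref{thm:bound}).
\item The outgoing clusters are in such states with probability tending to one, and their sizes are bounded in probability (Theorem \ref{thm:binding}). This covers Lennard-Jones forces, with or without Coulomb repulsion.
\item For exponentially decaying potentials, asymptotic completeness holds orbit by orbit, almost everywhere (Theorem \ref{thm:complete}).
\end{enumerate}
Completeness is proved by comparing volumes. We bound from above the volume of all orbits that leave through a given channel, and from below the volume of those that are asymptotic to non-interacting motions. The two bounds agree.

\subsection{Setup and notation for potentials and clusters}

The particles $i\in N:=\{1,\dots,n\}$ have masses $m_i>0$, positions $q_i\in\bR^d$, $d\ge1$, and momenta $p_i=m_i\dot q_i$. The Hamiltonian is
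\[H(p,q)=\sum_{i\in N}\frac{\|p_i\|^2}{2m_i}+V(q),\qquad V(q)=\sum_{i<j}V_{i,j}(q_i-q_j),\]
and $V_{j,i}(q):=V_{i,j}(-q)$. Each pair potential is either $C^2$ on $\bR^d$, or $C^2$ on $\bR^d\setminus\{0\}$ with limit $+\infty$ at the origin. The phase space $P$ is $\bR^{2dn}$ with the collisions of singular pairs removed. Liouville measure is denoted by $\lambda$, on every phase space that occurs.

\begin{definition}\label{def:adm}
The potential $V$ is \emph{admissible} if the following hold.
\begin{enumerate}[$\bullet$]
\item For some $\alpha>1/2$,
\begin{equation}\label{A1}
\partial^\gamma V_{i,j}(q)=\cO\big(\|q\|^{-\alpha-|\gamma|}\big)\qquad(\|q\|\to\infty,\ |\gamma|\le2).
\end{equation}
\item There are functions $\rho_{i,j}\ge0$ and a continuous non-increasing $\phi:[0,\infty)\to[0,\infty)$ such that, on the domain of $V_{i,j}$,
\begin{equation}\label{A2}
\|\nabla V_{i,j}(q)+\rho_{i,j}(q)\,q\|\le\phi(\|q\|),
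\end{equation}
and such that $U(r):=\int_r^\infty\phi(s)\,ds$ satisfies
\begin{equation}\label{A3}
I:=\int_{\bR^d}U(\|q\|)^{d/2}\,dq<\infty .
\end{equation}
\end{enumerate}
An admissible potential is \emph{exponentially decaying} if the $V_{i,j}$ are $C^3$ and, for some $\nu>0$, $\partial^\gamma V_{i,j}(q)=\cO(e^{-\nu\|q\|})$ as $\|q\|\to\infty$, for $|\gamma|\le3$.
\end{definition}

So $\phi$ bounds what is left of the force after a radial repulsion has been subtracted.

\begin{example}[Molecular and nuclear forces]\quad\\
Every non-singular potential satisfying \eqref{A1} with $\alpha>2$ is admissible. So is every potential with radial pair terms that satisfy \eqref{A1} and $V_{i,j}'(r)\le c(1+r)^{-3-\eps}$ for some $\eps>0$. This includes $ar^{-12}-br^{-6}+Z/r$ with $a>0$ and $Z\ge0$. Exponentially decaying examples are the Morse potential, smoothed at the origin, and the Yukawa combinations $(ae^{-\nu_1r}-be^{-\nu_2r})/r$ with $a>b\ge0$ and $\nu_1,\nu_2>0$. \eor
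\end{example}

From now on $V$ is admissible. On $\{H\le E\}$ the momenta are bounded and singular pairs stay apart, so the flow $\Phi$ is complete. By a theorem of \textsc{Derezi\'nski} (\cite{De1}, \cite[Theorem 5.4.1]{DG}), for $C^2$ pair potentials satisfying \eqref{A1} with some $\alpha>0$, the \emph{asymptotic velocities}
\[v^\pm(x):=\lim_{t\to\pm\infty}q(t,x)/t\]
exist for every initial condition $x$. This applies to our singular potentials as well, since they can be smoothed without changing a given orbit.

A \emph{cluster} is a non-empty set $C\subseteq N$. We write $m_C$, $p_C$ and $Q_C$ for its mass, total momentum and center of mass. Its \emph{internal state} $z_C$ consists of the momenta and positions of its particles in their center of mass frame. These states form the internal phase space $Z_C$, and $\Phi^C$ is the flow of the isolated cluster on $Z_C$. If $|C|=1$, then $Z_C$ is a point of measure one.

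For a partition $\cC$ of $N$ we use the linear coordinates
\[x=(w,Q,z),\qquad Q=(Q_C)_{C\in\cC},\quad w=\dot Q,\quad z=(z_C)_{C\in\cC}\in Z_\cC:=\prod_{C\in\cC}Z_C .\]
In these coordinates $\lambda$ is a product measure. We set
\[F_\cC:=\{(w,Q)\mid w_C\ne w_D\text{ for }C\ne D\}.\]
Finally, $P^+_\cC$ is the set of $x\in P$ for which $v_i^+(x)=v_j^+(x)$ holds exactly when $i$ and $j$ lie in the same cluster of $\cC$. These Borel sets partition $P$. The finest partition gives the free region of \cite{FKM}.

\subsection{Asymptotic binding}

\begin{definition}\label{def:bound}
The set of \emph{bound states} of a cluster $C$ is
\[B_C:=\{z\in Z_C\mid v^+(z)=v^-(z)=0\},\]
the asymptotic velocities being those of $\Phi^C$. We set $B_\cC:=\prod_{C\in\cC}B_C$.
\end{definition}

This definition only asks for sublinear growth. Nevertheless:

\begin{theorem}[Volume of the bound states]\label{thm:bound}\quad\\
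The invariant set $B_C$ is closed, and $\lambda(B_C)\le c\,I^{|C|-1}$, where $c$ depends only on $n$, $d$ and the masses.
\end{theorem}

By Poincar\'e's theorem, almost every bound state is therefore recurrent. Condition \eqref{A3} cannot be dropped: for two bodies with $V_{1,2}(q)=-U(\|q\|)$, the states of negative energy are bound, and their volume is a positive multiple of $I$.

\begin{theorem}[Asymptotic binding]\label{thm:binding}\quad\\
Let $\mu\ll\lambda$ be a probability measure on $P$ and let $\eps>0$. Then there are compact sets $B'_\cC\subseteq B_\cC$ such that for all large $t$
\[\sum_\cC\mu\big\{x\in P^+_\cC\ \big|\ z(t,x)\in B'_\cC\big\}\ \ge\ 1-\eps .\]
\end{theorem}

This is the qualitative form of Theorem \ref{thm:upper}. It is false in general if \eqref{A1} only holds with some $\alpha<1/2$, see Appendix \ref{app}.

\begin{corollary}\label{cor}\quad
\begin{enumerate}[1.]
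\item For almost every $x\in P$ and all $i\neq j$, either $\|q_i(t)-q_j(t)\|$ grows linearly, or $\liminf_{t\to\infty}\|q_i(t)-q_j(t)\|<\infty$.
\item The subsets $\{v^+=0\}$ and $\{v^-=0\}$ of $Z_N$ agree up to a null set.
\item If $\alpha>1$, then $q(t,x)-t\,v^+(x)$ is bounded in $\mu$-probability as $t\to\infty$, for every probability measure $\mu\ll\lambda$.
\end{enumerate}
\end{corollary}

\begin{earlier}[Size of the clusters]\quad\\
For individual orbits, \textsc{Derezi\'nski} and \textsc{G\'erard} \cite[Chapter 5]{DG} bound the size of the clusters by $\cO(t^{2/(2+\alpha)})$. Parabolic orbits attain this rate, and such bounds do not decide whether slowly dissolving clusters occur with positive probability. Item 2 of the corollary extends Schwarzschild's theorem on the improbability of capture (see \cite{SM}) from bounded orbits to orbits of sublinear growth. \eor
\end{earlier}

\subsection{Comparison with channel flows}

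The \emph{channel space} is the disjoint union
\[Y:=\bigsqcup_\cC\,F_\cC\times B_\cC .\]
On its piece with index $\cC$, the \emph{channel flow} is obtained by switching off all forces between different clusters:
\[\Phi^{(0)}_t(w,Q,z):=\big(w,\ Q+tw,\ (\Phi^C_tz_C)_{C\in\cC}\big).\]
Every point of $P\sqcup Y$ thus has an orbit in $\bR^{2dn}$, under $\Phi$ or $\Phi^{(0)}$ respectively. We call two such points \emph{asymptotic}, written $x\sim y$, if the distance between their orbits at time $t$ is $\cO(e^{-\beta t})$ as $t\to+\infty$, for some $\beta>0$. This is an equivalence relation. A set $A\subseteq Y$ is \emph{saturated} if it contains all points of $Y$ that are asymptotic to a point of $A$.

\begin{definition}\label{def:moeller}
The (forward) \emph{M\o ller correspondence} assigns to $A\subseteq Y$ the set
\[\Omega^+(A):=\{x\in P\mid x\sim y\text{ for some }y\in A\}.\]
\end{definition}

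If $A$ is Borel, then $\Omega^+(A)$ is the projection of a Borel set, hence Lebesgue measurable. Clearly $\Phi_t(\Omega^+(A))=\Omega^+(\Phi^{(0)}_tA)$.

\begin{theorem}[Asymptotic completeness]\label{thm:complete}\quad\\
Let $V$ be exponentially decaying.
\begin{enumerate}[1.]
\item \emph{(Existence)} Almost every $y\in Y$ is asymptotic to some $x\in P$.
\item \emph{(Completeness)} Almost every $x\in P$ is asymptotic to some $y\in Y$. One may require $y$ to lie in any prescribed subset of $Y$ of full measure, for example that its internal state be recurrent.
\item \emph{(Isometry)} $\lambda(\Omega^+(A))=\lambda(A)$ for every saturated Borel set $A\subseteq Y$.
\end{enumerate}
The same holds for $t\to-\infty$.
\end{theorem}

So, up to null sets, $\Omega^+$ is a measure preserving bijection from $Y/\!\sim$ to $P/\!\sim$ that conjugates the two flows. Classes appear because different orbits of a chaotic cluster can converge to each other. Where the clusters have no negative Lyapunov exponents, $\Omega^+$ is a point transformation (Remark \ref{rem:point}).

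\begin{earlier}[Completeness]\quad\\
For two bodies see \textsc{Simon} \cite{Sim} and \textsc{Herbst} \cite{He}. For $n$ bodies, \textsc{Hunziker} \cite{Hu} treats finite range, and \textsc{Derezi\'nski} and \textsc{G\'erard} \cite[Section 5.10]{DG} construct invertible M\o ller transformations for potentials decaying faster than every exponential. Such decay overcomes any instability of the clusters. Exponential decay does not: if two clusters separate with speed $v$, their interaction decays like $e^{-\nu vt}$, and the rate $\nu v$ can be far below their Lyapunov exponents. \eor
\end{earlier}

\begin{caveats}\quad\\
Attractive Newtonian forces are not admissible. For them even almost sure global existence for general $n$ is a well-known problem, see \cite{Kn,Qu}. For potentials of power decay we prove Theorems \ref{thm:bound} and \ref{thm:binding}, but not the existence of asymptotic orbits. Finally, bound states are shown to be almost surely recurrent, which is weaker than having bounded orbits. \eor
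\end{caveats}

\subsection{Summary: Main notations}

\begin{tabular}{ll}
$\phi,\ U,\ I$ & bounds on the attraction (Definition \ref{def:adm})\\
$P^+_\cC$ & states with final cluster decomposition $\cC$\\
$F_\cC,\ Z_\cC$ & external and internal phase spaces\\
$B_C,\ B_\cC$ & bound states (Definition \ref{def:bound})\\
$\Phi,\ \Phi^C,\ \Phi^{(0)}$ & $n$-body flow, flow of an isolated cluster, channel flow\\
$\Omega^+$ & M\o ller correspondence (Definition \ref{def:moeller})\\
$\cT_C(\sigma,R)$ & tree regions (equation \eqref{tree})\\
$a^+(x)$ & asymptotic data of the cluster centers (Lemma \ref{lem:ext})
\end{tabular}

\section{What does it take to stay bound?}\label{sec:bound}

We will show that a group of particles at distance $r$ from the rest of a bound cluster has momentum at most of order $\sqrt{U(r/c)}$. For two bodies this is the usual escape velocity. For more bodies the group may collide with the others, or split, before it can escape. A convex function will keep track of all these possibilities at once.

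In this section $C$ is a cluster, described in its center of mass frame and subject to continuous external forces $\eta_i$:
\begin{equation}\label{forced}
m_i\ddot q_i=-\sum_{j\in C\setminus\{i\}}\nabla V_{i,j}(q_i-q_j)+\eta_i(t),\qquad\sum_{i\in C}m_iq_i=0 .
\end{equation}
We set $\eta:=\sum_i\|\eta_i\|$. Choose a unit vector $\omega\in\bR^d$, a number $y\in\bR$ and a $C^2$ function $\ell\ge0$ on a time interval. With $x_i:=\langle\omega,q_i\rangle$ and $m_{\min}:=\min_im_i$, define for $A\subseteq C$
\[J_A(t):=\sum_{i\in A}m_i\big(x_i(t)-y\big)-\kappa_A\,\ell(t),\qquad\kappa_A:=\frac{m_A(m_C-m_A)}{2m_{\min}},\]
and let $J:=\max_{A\subseteq C}J_A$. The device of maximizing over clusterings with a penalty goes back to \textsc{Graf} \cite{Gr} and \textsc{Derezi\'nski} \cite{De1}. This one-dimensional variant can be localized at any gap of the configuration, and it sees repulsion with a favorable sign.

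\begin{lemma}\label{lem:convex}
Let $\psi\ge0$ be continuous, with
\[n^2\phi(\ell)+\eta+\kappa_A\ddot\ell\le\psi\qquad(\emptyset\ne A\subsetneq C).\]
If $\ddot\Psi=\psi$, then $J+\Psi$ is convex.
\end{lemma}

\pf{Proof}
Suppose that $A$ attains the maximum at time $t$. We claim that $\ddot J_A(t)\ge-\psi(t)$. For $A=\emptyset$ and $A=C$ the function $J_A$ is constant. Otherwise let $i\in A$ and $j\in C\setminus A$. The inequalities $J_A\ge J_{A\setminus\{i\}}$ and $J_A\ge J_{A\cup\{j\}}$ read
\[x_i-y\ge\ell\,\frac{m_C-2m_A+m_i}{2m_{\min}},\qquad x_j-y\le\ell\,\frac{m_C-2m_A-m_j}{2m_{\min}} .\]
Hence $x_i-x_j\ge\ell$, and \eqref{A2} gives
\[-\langle\omega,\nabla V_{i,j}(q_i-q_j)\rangle\ge\rho_{i,j}(q_i-q_j)\,(x_i-x_j)-\phi(\|q_i-q_j\|)\ge-\phi(\ell).\]
The forces within $A$ cancel. So $\ddot J_A\ge-n^2\phi(\ell)-\eta-\kappa_A\ddot\ell\ge-\psi$ at time $t$, as claimed.

If $J+\Psi$ were not convex, then for some $\eps>0$ and some affine function $l$, the function $J+\Psi+\eps t^2-l$ would have an interior maximum. The same point would be a maximum of $J_A+\Psi+\eps t^2-l$, for any $A$ that is maximizing there. This contradicts the claim.
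\eop

\begin{prop}[Momentum bound]\label{prop:mom}\quad\\
There is a constant $c_0\ge1$, depending only on $n$, $d$ and the masses, with the following property. Let \eqref{forced} hold on $[t-T,t+T]$, and set
\begin{equation}\label{sigma}
\sigma:=\max_{i\in C,\,\pm}\frac{\|q_i(t\pm T)-q_i(t)\|}{T}+\int_{t-T}^{t+T}\eta(s)\,ds .
\end{equation}
If $\emptyset\ne S\subsetneq C$ and $\|q_i(t)-q_j(t)\|\ge r\ge0$ for all $i\in S$, $j\in C\setminus S$, then
\[\|p_S(t)\|\le c_0\Big(\sqrt{U(r/c_0)}+\sigma\Big).\]
\end{prop}

\pf{Proof}
We may take $t=0$.

\noindent$\bullet$ First let $\emptyset\ne A\subsetneq C$ be cut off by a slab, that is,
\[\min_{i\in A}x_i(0)-\max_{j\in C\setminus A}x_j(0)\ge s\ge0 .\]
Let $y$ be the midpoint of this gap, and $\ell(t):=\ell_0+ut$ with $\ell_0:=s\,m_{\min}/m_N$ and $u>0$. For every $A'\subseteq C$ we have $|\kappa_A-\kappa_{A'}|\le m_{A\triangle A'}\,m_N/(2m_{\min})$, so that
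\[J_A(0)-J_{A'}(0)\ge m_{A\triangle A'}\Big(\frac s2-\frac{\ell_0\,m_N}{2m_{\min}}\Big)=0 .\]
Thus $A$ is maximizing at time $0$, and the right derivative of $J$ there is at least $\dot J_A(0)$. Lemma \ref{lem:convex} on $[0,T]$, with $\psi=n^2\phi(\ell)+\eta$, yields
\[\langle\omega,p_A(0)\rangle-\kappa_Au\ \le\ \frac{J(T)-J(0)}T+\int_0^T\psi\ \le\ (m_N+1)\,\sigma+\frac{n^2U(\ell_0)}u .\]
In the last step we used that $\ell$ is increasing. Now minimize over $u$, and apply the same argument to the time reversed motion. The result is
\begin{equation}\label{slab}
|\langle\omega,p_A(0)\rangle|\le2n\sqrt{\kappa_A\,U(s\,m_{\min}/m_N)}+(m_N+1)\,\sigma .
\end{equation}

\noindent$\bullet$ There is $\theta=\theta(n,d)>0$ such that for any family of at most $n^2$ vectors $\zeta\in\bR^d$, some unit vector $\omega$ satisfies $|\langle\omega,\zeta\rangle|\ge\theta\|\zeta\|$ for all of them. Indeed, for small $\theta$ each vector excludes only a small fraction of the sphere. Apply this to $p_S(0)$ and to the vectors $q_i(0)-q_j(0)$ with $i\in S$, $j\in C\setminus S$.

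Order the particles according to $x_i(0)$. Wherever this list passes from $S$ to its complement or back, there is a gap of width at least $\theta r$. Hence the indicator function of $S$ is a constant plus a signed sum of at most $n-1$ indicator functions of sets $A$ as above, with $s=\theta r$. As $p_C=0$, we get $\theta\|p_S(0)\|\le\sum_A|\langle\omega,p_A(0)\rangle|$. Now use \eqref{slab}.
\eop

To convert this into a volume estimate we use spanning trees, as is customary for cluster expansions (see \textsc{Penrose} \cite{Pen}). Take a tree with vertex set $C$ and orient its edges. For an edge $e=(i,j)$, let $S_e$ be the component containing $i$ after $e$ has been removed, and put
\[\xi_e:=q_i-q_j,\qquad\pi_e:=p_{S_e}.\]
Since $p_C=0$, we have
\begin{equation}\label{kirchhoff}
p_i=\sum_{e=(i,\cdot)}\pi_e-\sum_{e=(\cdot,i)}\pi_e ,
\end{equation}
and thus $\sum_i\langle p_i,dq_i\rangle=\sum_e\langle\pi_e,d\xi_e\rangle$. So the $(\pi_e,\xi_e)$ are canonical coordinates on $Z_C$. We define the closed sets
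\begin{equation}\label{tree}
\cT_C(\sigma,R):=\bigcup_{\text{trees}}\Big\{\|\xi_e\|\le R,\ \ \|\pi_e\|\le c_0\big(\sqrt{U(\|\xi_e\|/c_0)}+\sigma\big)\ \text{ for all }e\Big\},
\end{equation}
and $\cT_C:=\cT_C(0,\infty)$. The products over $C\in\cC$ are denoted by $\cT_\cC(\sigma,R)$ and $\cT_\cC$.

For a tree of minimal total length, the distance between $S_e$ and $C\setminus S_e$ equals $\|\xi_e\|$, since otherwise $e$ could be exchanged for a shorter edge. So in the situation of Proposition \ref{prop:mom},
\begin{equation}\label{intree}
z_C(t)\in\cT_C(\sigma,R)\quad\text{if the cluster has diameter at most $R$ at time $t$.}
\end{equation}

\begin{lemma}\label{lem:vol}
We have $\lambda(\cT_C)\le c\,I^{|C|-1}$. Moreover, $\lambda\big(\cT_\cC(\sigma,R)\setminus\cT_\cC\big)\to0$ as the product $\sigma R$ tends to zero.
\end{lemma}

\pf{Proof}
Let $u(\xi):=\sqrt{U(\|\xi\|/c_0)}$, so that $\|u\|_{L^d}^d=c_0^dI$. For $\sigma=0$, $R=\infty$ the volume allowed for one edge is a constant multiple of $\|u\|^d_{L^d}$. For general $\sigma$ and $R$, the additional volume is the same multiple of
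\[\int_{\|\xi\|\le R}\big((u+\sigma)^d-u^d\big)\,d\xi\ \le\ \big(\|u\|_{L^d}+2\sigma R\big)^d-\|u\|_{L^d}^d ,\]
by Minkowski's inequality. Both claims follow by taking products over the edges and summing over the finitely many trees.
\eop

\pf{Proof of Theorem \ref{thm:bound}}
By Lemma \ref{lem:vol} it suffices to show that
\begin{equation}\label{maxinv}
B_C=\{z\in Z_C\mid\Phi^C_tz\in\cT_C\text{ for all }t\in\bR\}.
\end{equation}
For a bound state and $\eta=0$, the number $\sigma$ in \eqref{sigma} tends to zero as $T\to\infty$. So \eqref{intree} gives the inclusion ``$\subseteq$''.

Conversely, let the orbit of $z$ stay in $\cT_C$, and let $D\subseteq C$ be the set of all particles with a given forward asymptotic velocity. For any tree, \eqref{kirchhoff} expresses $p_D$ as a signed sum of the $\pi_e$ over the edges that join $D$ to $C\setminus D$. The lengths of all such edges tend to infinity, and $U(\infty)=0$. Hence $p_D(t)\to0$, so the asymptotic velocity of $D$ vanishes. Thus $v^+(z)=0$, and likewise $v^-(z)=0$.
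\eop

\section{Binding of the clusters (power decay)}\label{sec:binding}

Fix a partition $\cC$ and let $x\in P^+_\cC$. Distances between different clusters grow linearly. So each $C\in\cC$, seen from its center of mass, obeys \eqref{forced} with
\begin{equation}\label{eta}
\eta(t)=\cO(t^{-1-\alpha})=o(t^{-3/2}).
\end{equation}
In the next two lemmas, no uniformity in $x$ is claimed or needed.

\begin{lemma}[Internal motion]\label{lem:int}
Let $x\in P_\cC^+$.
\begin{enumerate}[1.]
\item The diameter of each $C\in\cC$ is $o(\sqrt t\,)$ as $t\to\infty$.
\item For every $\delta>0$ we have $z(t,x)\in\cT_\cC(\delta/\sqrt t,\sqrt t\,)$ for all large $t$.
\item All limit points of $z(t,x)$ in $Z_\cC$, as $t\to\infty$, belong to $B_\cC$.
\end{enumerate}
\end{lemma}

\pf{Proof}
1. As $U$ is monotone, \eqref{A3} implies $U(r)=o(r^{-2})$. Since $r\phi(2r)\le U(r)$, we get $\phi(r)=o(r^{-3})$. Take $y=0$ and $\ell(t)=\eps\sqrt t$. Then $\ddot\ell=-\eps t^{-3/2}/4$, whereas $\phi(\ell)+\eta=o(t^{-3/2})$. So for large $t$ Lemma \ref{lem:convex} applies with $\psi=0$, and $J$ is convex. Also $0\le J=o(t)$, because the particles of $C$ have a common asymptotic velocity. Hence $J$ is eventually non-increasing, and
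\[m_i\langle\omega,q_i(t)-Q_C(t)\rangle\le J(t)+\kappa_{\{i\}}\eps\sqrt t\le\cO(1)+\kappa_{\{i\}}\eps\sqrt t .\]
Here $\omega$ and $\eps>0$ are arbitrary.

2. Take $T=t/2$ in \eqref{sigma}. By item 1 and \eqref{eta}, $\sigma=o(t^{-1/2})$. Now use \eqref{intree}.

3. Let $t_k\to\infty$ and $z_C(t_k)\to z$. The external forces tend to zero, so $z_C(t_k+s)\to\Phi^C_sz$ for every $s\in\bR$. By item 2, $\Phi_s^Cz\in\cT_C$. So $z\in B_C$ by \eqref{maxinv}.
\eop

For the cluster centers we use a correction of the type introduced by \textsc{Dollard} \cite{Do}, compare \cite[Chapter 5]{DG} and \cite[Section 5]{FKM}. If the clusters were points, their accelerations would be
\[G(Q)_C:=-\frac1{m_C}\sum_{D\in\cC\setminus\{C\}}\ \sum_{i\in C,\,j\in D}\nabla V_{i,j}(Q_C-Q_D).\]
For $w$ with distinct components, set $W(t,w):=-\int_1^ts\,G(sw)\,ds$. If \eqref{A1} holds with some $\alpha>1$, set $W:=0$ instead. Let
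\[a(t,x):=\big(w(t),\ Q(t)-t\,w(t)-W(t,w(t))\big)\in F_\cC .\]
The map $x\mapsto(a(t,x),z(t,x))$ is $\Phi_t$ followed by a shear. So on its domain it is injective and preserves $\lambda$.

\begin{lemma}[External motion]\label{lem:ext}
For $x\in P^+_\cC$ the limit $a^+(x):=\lim_{t\to\infty}a(t,x)$ exists in $F_\cC$.
\end{lemma}

\pf{Proof}
As $\dot w=\cO(t^{-1-\alpha})$, the velocities $w_C(t)$ converge. Their limits are the asymptotic velocities of the clusters, which are distinct. Let $b(t)$ be the second component of $a(t,x)$. If $\alpha>1$, then $\dot b=-t\dot w$ is integrable.

Otherwise we may assume $1/2<\alpha<1$. Integration of $-t\dot w$ gives $Q-tw=\cO(t^{1-\alpha})$. We have
\[\dot b=-t\big(\dot w-G(Q)\big)-t\big(G(Q)-G(tw)\big)-D_wW\,\dot w .\]
By \eqref{A1} and Lemma \ref{lem:int}.1 the first term is $\cO(t^{-1/2-\alpha})$. The second is $\cO(t^{-2\alpha})$. So is the third, since $D_wW=\cO(t^{1-\alpha})$. Thus $\dot b$ is integrable.
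\eop

\begin{theorem}[Upper bound for a channel]\label{thm:upper}\quad\\
For compact $K\subseteq F_\cC$ let $X_K:=\{x\in P^+_\cC\mid a^+(x)\in K\}$. Then
\begin{equation}\label{upper}
\lambda(X_K)\le\lambda(K)\,\lambda(B_\cC)<\infty ,
\end{equation}
and for every Borel set $A\subseteq Z_\cC$
\begin{equation}\label{upperA}
\limsup_{t\to\infty}\lambda\{x\in X_K\mid z(t,x)\in A\}\le\lambda(K)\,\lambda(A\cap B_\cC).
\end{equation}
\end{theorem}

\pf{Proof}
Let $\eps>0$ and let $K'\subseteq F_\cC$ be a compact neighborhood of $K$. As $\lambda(\cT_\cC)<\infty$, there is a compact set $D\subseteq\cT_\cC\setminus B_\cC$ with $\lambda(\cT_\cC\setminus(B_\cC\cup D))\le\eps$. By Lemma \ref{lem:vol} there is $\delta>0$ such that
\[Z^t:=\cT_\cC(\delta/\sqrt t,\sqrt t\,)\setminus D\qquad\text{satisfies}\qquad\lambda(Z^t\setminus B_\cC)\le2\eps\quad(t>0).\]
Let $X^t$ be the set of $x\in X_K$ with $a(t,x)\in K'$ and $z(t,x)\in Z^t$. By conservation of volume,
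\begin{equation}\label{liouville}
\lambda\{x\in X^t\mid z(t,x)\in A\}\le\lambda(K')\big(\lambda(A\cap B_\cC)+2\eps\big).
\end{equation}
By Lemmas \ref{lem:int} and \ref{lem:ext}, every $x\in X_K$ belongs to $X^t$ for all large $t$. Fatou's lemma and \eqref{liouville} with $A=Z_\cC$ give $\lambda(X_K)\le\lambda(K')(\lambda(B_\cC)+2\eps)$. In particular $\lambda(X_K)$ is finite, and therefore $\lambda(X_K\setminus X^t)\to0$. So the right hand side of \eqref{liouville} also bounds the left hand side of \eqref{upperA}. Finally let $\eps\searrow0$ and $K'\searrow K$.
\eop

\pf{Proof of Theorem \ref{thm:binding}}
Choose compact sets $K_\cC\subseteq F_\cC$ such that the union of the $X_{K_\cC}$ has $\mu$-measure at least $1-\eps/2$. Choose $\delta>0$ such that all sets of $\lambda$-measure less than $\delta$ have $\mu$-measure less than $\eps/2$. By Theorem \ref{thm:bound} there are compact $B'_\cC\subseteq B_\cC$ with $\sum_\cC\lambda(K_\cC)\lambda(B_\cC\setminus B'_\cC)<\delta$. Now apply \eqref{upperA} with $A=Z_\cC\setminus B'_\cC$.
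\eop

\pf{Proof of Corollary \ref{cor}}
If $x$ violates item 1, then $z(t,x)$ eventually leaves every compact set. If the internal state of the whole system lies in the invariant set $\{v^+=0\}\setminus B_N$, then it never enters $B_N$. By Theorem \ref{thm:binding}, neither of these sets of initial conditions carries a probability measure $\mu\ll\lambda$. With time reversal this proves items 1 and 2. For $\alpha>1$ we have $t\,(w(t)-w(\infty))\to0$, so $Q(t)-t\,w(\infty)$ converges by Lemma \ref{lem:ext}. Item 3 now follows from Theorem \ref{thm:binding}.
\eop

\section{The M\o ller correspondence (exponential decay)}\label{sec:moeller}

In this section $V$ is exponentially decaying. The following estimate is the counterpart of \eqref{upper}.

\begin{prop}[Lower bound for a channel]\label{prop:lower}\quad\\
For every compact $\Lambda\subseteq F_\cC\times B_\cC$ we have $\lambda(\Omega^+(\Lambda))\ge\lambda(\Lambda)$.
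\end{prop}

The proof is modelled on \textsc{Pesin}'s theorem on the absolute continuity of stable manifolds \cite{Pes}, and it uses his adapted norms. The only results we quote are Birkhoff's ergodic theorem and the theorem of \textsc{Oseledets} \cite{Os}, in the following form. Consider a measurable cocycle of matrices $A(z)$, with $A$ and $A^{-1}$ bounded, over an invertible transformation that preserves a finite measure. Denote its iterates by $A^{(k)}(z)$, $k\in\mathbb Z$. Then almost everywhere there is a measurable invariant splitting into subspaces, on each of which $k^{-1}\log\|A^{(k)}(z)\xi\|$, $\xi\ne0$, converges to a single Lyapunov exponent as $k\to\pm\infty$. It is Theorem \ref{thm:bound} that supplies the finite measure.

\pf{Proof}
We may assume that $\lambda(\Lambda)>0$ and $|\cC|\ge2$. Fix $\eps\in(0,1/4)$.

\medskip\noindent$\bullet$ \emph{Removing the singularities.}
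Let $E>0$ bound the energy of the channel flow on $\Lambda$, and let $E'>E+\sum_{i<j}|\inf V_{i,j}|$. Replace each singular $V_{i,j}$ by $\vartheta\circ V_{i,j}$, where $\vartheta$ is smooth, non-decreasing, eventually constant, and the identity on $(-\infty,E']$. This changes neither flow at energies $\le E$. An orbit of the modified system that is asymptotic to a point of $\Lambda$ has energy $\le E$, so it is an orbit of the original system.

We may therefore assume that the pair potentials have bounded derivatives up to order three on $\bR^d$. Let $B$ be the part of the original set $B_\cC$ with internal energy $\le E$. It is invariant and has finite measure.

Let $f:=\Phi^{(0)}_1$ and $g:=\Phi_1$, both regarded as maps of $\bR^{2dn}$, with the Euclidean norm of the coordinates $(w,Q,z)$. They preserve $\lambda$, and $Df^{\pm1}$, $D^2f$, $D^2g$ are bounded. For $y=(w,Q,z)\in\Lambda$ we write $y_j:=f^j(y)$, and $z_j$ for its internal part. The derivative $A(z):=Df(y)$ depends only on $z$. We set $A_j:=A(z_j)$.

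\medskip\noindent$\bullet$ \emph{Adapted norms.}
Let $v>0$ be the minimum of $\|w_C-w_D\|$ over $\Lambda$ and $C\ne D$. Choose $\beta\in(0,\nu v/2)$ such that, almost everywhere on $B$, the number $-\beta$ is not a Lyapunov exponent of $A$. This excludes only countably many values. Split $\bR^{2dn}=E^s(z)\oplus E^u(z)$ according to whether the exponents are smaller or larger than $-\beta$. For $\xi=\xi^s+\xi^u$, the seminorms
\[|\xi|^s_z:=\sup_{k\ge0}e^{\beta k}\|A^{(k)}(z)\xi^s\|,\qquad|\xi|^u_z:=\sup_{k\le0}e^{\beta k}\|A^{(k)}(z)\xi^u\|\]
are finite. They satisfy $\|\xi\|\le|\xi|^s_z+|\xi|^u_z$ and
\begin{equation}\label{adapted}
|A(z)\xi|^s_{z_1}\le e^{-\beta}|\xi|^s_z,\qquad|A(z)\xi|^u_{z_1}\ge e^{-\beta}|\xi|^u_z .
\end{equation}
Let $\chi(z)$ be the maximum of both seminorms on the unit sphere. Since $A^{\pm1}$ are bounded, the reverse inequalities in \eqref{adapted} hold up to constant factors. So $\log\chi(z_1)-\log\chi(z)$ is bounded. By Birkhoff's theorem $j^{-1}\log\chi(z_j)$ converges almost everywhere. By invariance of $\lambda$ it tends to zero in measure, so the limit is zero.

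Along the channel orbit of $y\in\Lambda$, different clusters are at distance at least $vt-o(t)$. So along this orbit the two vector fields, and their first derivatives, differ by at most $e^{-\nu vt+o(t)}$. Using Gronwall's lemma, we conclude that for almost every $y\in\Lambda$ there is a $j_0$ with
\begin{equation}\label{small}
\begin{gathered}
\|g(y_j)-f(y_j)\|+\|Dg(y_j)-A_j\|\le e^{-2\beta j},\\
4e^\beta\chi(z_{j+1})\le e^{\beta j/2}
\end{gathered}
\qquad(j\ge j_0).
\end{equation}
Let $\Lambda'\subseteq\Lambda$ be a compact set on which one $j_0$ works, with $\lambda(\Lambda\setminus\Lambda')\le\eps$.

\medskip\noindent$\bullet$ \emph{Boundary conditions.}
The splitting is only measurable, so we replace it by locally constant subspaces. For almost every $z\in B$ there are subspaces $L,L'$, spanned by rational vectors, with $\dim L=\dim E^u(z)$, $\dim L'=\dim E^s(z)$ and
\begin{equation}\label{cones}
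|\xi|_z^s\le\tfrac12|\xi|_z^u\quad(\xi\in L),\qquad|\xi|_z^u\le\tfrac12|\xi|_z^s\quad(\xi\in L').
\end{equation}
Let $(L(z),L'(z))$ be the first such pair in a fixed enumeration. By inner regularity there are a compact set $B'\subseteq B$, with $\lambda(B\setminus B')$ as small as we wish, and $r_0>0$, such that points of $B'$ at distance less than $r_0$ have the same pair. For integers $T>\tau\ge j_0$ consider the compact set
\[\Lambda_T:=\{y\in\Lambda'\mid z_\tau\in B',\ z_T\in B'\}.\]
By invariance of $\lambda$ on $B$, we can choose $B'$ so that $\lambda(\Lambda_T)\ge\lambda(\Lambda)-2\eps$ for all $\tau$ and $T$.

\medskip\noindent$\bullet$ \emph{The linear problem.}
For $y\in\Lambda_T$ let $\cX$ be the space of sequences $\xi=(\xi_\tau,\dots,\xi_T)$ with $\xi_\tau\in L:=L(z_\tau)$ and $\xi_T\in L':=L'(z_T)$. We norm it by $\|\xi\|_*:=\max_je^{\beta j}\|\xi_j\|$. As $\dim E^s$ is constant along orbits, $\dim L+\dim L'=2dn$. So
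\[\cL:\cX\to(\bR^{2dn})^{T-\tau},\qquad(\cL\xi)_j:=\xi_{j+1}-A_j\xi_j\quad(\tau\le j<T)\]
acts between spaces of equal dimension. We claim that
\begin{equation}\label{green}
\|\xi\|_*\le\sum_{j=\tau}^{T-1}e^{3\beta j/2}\,\|(\cL\xi)_j\| .
\end{equation}
Put $s_j:=e^{\beta j}|\xi_j|^s_{z_j}$, $u_j:=e^{\beta j}|\xi_j|^u_{z_j}$ and $r_j:=\frac14e^{3\beta j/2}\|(\cL\xi)_j\|$. By \eqref{adapted} and \eqref{small},
\begin{equation}\label{su}
s_{j+1}\le s_j+r_j,\qquad u_j\le u_{j+1}+r_j .
\end{equation}
By \eqref{cones}, $s_\tau\le u_\tau/2$ and $u_T\le s_T/2$. So the maximum $M$ of all $s_j$ and $u_j$ satisfies $M\le M/2+\sum_j r_j$. As $\|\xi\|_*\le2M$, this proves \eqref{green}. In particular $\cL$ is invertible.

\medskip\noindent$\bullet$ \emph{The nonlinear problem.}
The sequence $x_j=y_j+\xi_j$ is an orbit of $g$ if and only if $\cL\xi=\cN(\xi)$, where
\[\cN(\xi)_j:=g(y_j+\xi_j)-f(y_j)-A_j\xi_j .\]
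By \eqref{small} there is a constant $c_1\ge\sup\|D^2f\|$, independent of $y$, $\tau$ and $T$, such that for $\|\xi\|_*\le1$
\begin{equation}\label{nonlin}
\|\cN(\xi)_j\|\le c_1e^{-2\beta j},\qquad\|Dg(y_j+\xi_j)-A_j\|\le c_1e^{-\beta j}.
\end{equation}
We now fix $\tau\ge j_0$ so large that
\[c_1\sum_{j\ge\tau}e^{-\beta j/2}\le\eps\qquad\text{and}\qquad2e^{-\beta\tau}<r_0 .\]
By \eqref{green} and \eqref{nonlin}, on the closed unit ball of $\cX$ the map $\cL^{-1}\cN$ has norm and Lipschitz constant at most $\eps$. So it has a unique fixed point $\xi$ there. We define
\[h:f^\tau(\Lambda_T)\to\bR^{2dn},\qquad h(y_\tau):=x_\tau=y_\tau+\xi_\tau .\]
Since $L$ and $L'$ are locally constant and the fixed point is unique, $h$ is continuous.

The map $h$ is also injective. Suppose that $y,y'\in\Lambda_T$ give the same orbit of $g$, and let $\zeta_j:=y'_j-y_j=\xi_j-\xi'_j$. Then $\|\zeta_j\|\le2e^{-\beta j}<r_0$. So $y$ and $y'$ have the same subspaces $L,L'$, and $\zeta\in\cX$. By Taylor's formula for $f$,
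\[\|(\cL\zeta)_j\|\le c_1\|\zeta_j\|^2\le2c_1e^{-2\beta j}\|\zeta\|_* .\]
Thus $\|\zeta\|_*\le2\eps\|\zeta\|_*$ by \eqref{green}, and $\zeta=0$.

\medskip\noindent$\bullet$ \emph{The Jacobian.}
Let $\Pi$ and $\Pi'$ be the orthogonal projections onto $L^\perp$ and $L'^\perp$, and set
\[\Psi_f(x):=\big(\Pi x,\ \Pi'f^{T-\tau}(x)\big),\qquad\Psi_g(x):=\big(\Pi x,\ \Pi'g^{T-\tau}(x)\big).\]
The boundary conditions say that $\Psi_g\circ h=\Psi_f$ near $y_\tau$ in the domain of $h$. With respect to orthonormal bases,
\begin{equation}\label{det}
|\det D\Psi_f(y_\tau)|=\big|\det\big(\Pi'A_{T-1}\cdots A_\tau|_L\big)\big|=|\det\cL| .
\end{equation}
The first equality follows by splitting $\bR^{2dn}=L\oplus L^\perp$. For the second, row operations turn $(\cL\xi)_j$ into $\xi_{j+1}-A_j\cdots A_\tau\xi_\tau$. The resulting matrix is block triangular. It has identity blocks for $\xi_{\tau+1},\dots,\xi_{T-1}$ and for $\xi_T\in L'$, and the remaining block is $-\Pi'A_{T-1}\cdots A_\tau|_L$. In the same way,
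\[|\det D\Psi_g(x_\tau)|=\big|\det\big(\cL-D\cN(\xi)\big)\big| .\]

Write $\Gamma:=\cL^{-1}D\cN(\xi)=\sum_j\Gamma_j$, where $\Gamma_j$ comes from the $j$-th component of $\cN$. Each $\Gamma_j$ has rank at most $2dn$, and $\sum_j\|\Gamma_j\|_*\le\eps$ by \eqref{green} and \eqref{nonlin}. The modulus of a trace is at most the rank times the operator norm. Hence
\[|\log\det(1-\Gamma)|=\Big|\int_0^1\sum_j\operatorname{tr}\big((1-s\Gamma)^{-1}\Gamma_j\big)\,ds\Big|\le\frac{2dn\,\eps}{1-\eps}\le4dn\,\eps .\]
So near each point of its domain, $h$ is the restriction of a local diffeomorphism $\Psi_g^{-1}\circ\Psi_f$. By \eqref{det}, the Jacobian of this map at points of that domain has modulus at least $e^{-4dn\eps}$. As $h$ is injective, we obtain, \emph{uniformly in $T$},
\begin{equation}\label{image}
\lambda\big(h(f^\tau(\Lambda_T))\big)\ge e^{-4dn\eps}\big(\lambda(\Lambda)-2\eps\big).
\end{equation}

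\medskip\noindent$\bullet$ \emph{The limit $T\to\infty$.}
The sets
\[\Omega_T:=\big\{x\ \big|\ \exists\,y\in\Lambda':\ \|g^j(x)-f^j(y)\|\le e^{-\beta j}\text{ for }\tau\le j\le T\big\}\]
are compact and decrease with $T$. They contain $g^{-\tau}(h(f^\tau(\Lambda_T)))$, so the right hand side of \eqref{image} is a lower bound for the measure of their intersection. For $x$ in this intersection, compactness of $\Lambda'$ provides one $y$ that works for all $T$. Gronwall's lemma extends the exponential convergence from integer to real times, so $x\sim y$. Now let $\eps\searrow0$.
\eop

\pf{Proof of Theorem \ref{thm:complete}}
By inner regularity, Proposition \ref{prop:lower} gives
\begin{equation}\label{lowerA}
\lambda(\Omega^+(A))\ge\lambda(A)\qquad\text{for all Borel sets }A\subseteq F_\cC\times B_\cC .
\end{equation}
If $x\sim(w,Q,z)\in F_\cC\times B_\cC$, then $x\in P^+_\cC$ and $a^+(x)=(w,Q)$; recall that now $W=0$. Likewise, asymptotic points of $Y$ have the same $\cC$, $w$ and $Q$. So for compact $K\subseteq F_\cC$ the set $K\times B_\cC$ is saturated, and $\Omega^+(K\times B_\cC)\subseteq X_K$.
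\begin{enumerate}[1.]
\item The set of $y$ that are asymptotic to no $x\in P$ is measurable, its complement being the projection of a Borel set. By Proposition \ref{prop:lower} all its compact subsets are null. So it is null.
\item Let $Y'\subseteq Y$ be a Borel set of full measure, and $A:=Y'\cap(K\times B_\cC)$. By \eqref{lowerA} and \eqref{upper},
\begin{equation}\label{equal}
\lambda(K)\lambda(B_\cC)\le\lambda(\Omega^+(A))\le\lambda(X_K)\le\lambda(K)\lambda(B_\cC)<\infty .
\end{equation}
So $\Omega^+(A)$ has full measure in $X_K$. By Lemma \ref{lem:ext}, countably many sets $X_K$ cover $P$.
\item First let $A\subseteq K\times B_\cC$ be saturated, and $A':=(K\times B_\cC)\setminus A$. Then $\Omega^+(A)$ and $\Omega^+(A')$ are disjoint subsets of $X_K$. By \eqref{upper} their measures add up to at most $\lambda(A)+\lambda(A')$. So \eqref{lowerA} is an equality for both. The general case follows by exhausting each $F_\cC$ with compact sets and summing over $\cC$.
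\end{enumerate}
Time reversal gives the statements for $t\to-\infty$.
\eop

\begin{remark}[Clusters without negative exponents]\label{rem:point}\quad\\
Consider $y\in Y$ whose Lyapunov exponents are all non-negative. Then $E^s=\{0\}$ for every $\beta>0$. Outside a null set of such $y$, we have $j^{-1}\log\chi(z_j)\to0$ for all rational $\beta>0$. Let $\zeta_j$ be the difference of two orbits of $f$, or of two orbits of $g$, that are asymptotic to $y$. For small rational $\beta$ and large $j$,
\[\|\zeta_j\|\le e^{-2\beta j}\qquad\text{and}\qquad\|\zeta_{j+1}-A_j\zeta_j\|\le e^{-\beta j}\|\zeta_j\| .\]
Then $u_j\to0$, and \eqref{su} gives \eqref{green} with $T=\infty$. For large $\tau$ this forces $\zeta=0$. So on this part of $Y$, up to a null set, $\Omega^+$ is an injective, measure preserving point transformation. \eor
\end{remark}

\section{On the scattering relation}

We end with a consequence for the quantities seen in a scattering experiment: the types of the clusters and the lines on which they move. Let $F:=\bigsqcup_\cC F_\cC$, and let $\hat\lambda$ be the measure that equals $\lambda(B_\cC)\,\lambda$ on $F_\cC$. For exponentially decaying $V$, every orbit has incoming and outgoing data
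\[a^\pm(x)=\lim_{t\to\pm\infty}\big(w(t),\,Q(t)-tw(t)\big)\in F,\]
taken with respect to its initial and its final cluster decomposition. Write $\mathcal R(w,Q):=(-w,Q)$.

\begin{corollary}[Detailed balance]\quad\\
For exponentially decaying $V$, both marginals of the measure $(a^-,a^+)_*\lambda$ on $F\times F$ equal $\hat\lambda$. This measure is invariant under $(a,a')\mapsto(\mathcal Ra',\mathcal Ra)$.
\end{corollary}

\pf{Proof}
By \eqref{equal} the second marginal agrees with $\hat\lambda$ on compact sets. Reversal of all momenta preserves $\lambda$ and transforms $(a^-,a^+)$ into $(\mathcal Ra^+,\mathcal Ra^-)$. This gives the other two assertions.
\eop

So scattering defines transition probabilities on $F$ that preserve $\hat\lambda$. The statistical weight of a channel is exactly the volume of its bound states, whatever their dynamics.

For power decay we only have the inequality \eqref{upper}. Whether it is always an equality is a precise form of Hunziker's stability problem for such potentials, and we leave it open. We also do not know whether Theorem \ref{thm:binding} survives for short range attractions with $I=\infty$.

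\appendix
\section{The exponent $1/2$}\label{app}

\textsc{Yafaev} \cite{Ya} found additional scattering channels for quantum three-body systems with $\alpha<1/2$. The following is a classical version of his mechanism: a distant third particle presses two repelling particles against each other. All forces are repulsive, so \eqref{A2} and \eqref{A3} hold with $\phi=0$.

\begin{prop}
Let $d=1$, $n=3$, $m_1=m_2=2$, $m_3=1$, and
\[V_{1,2}(q)=q^{-2},\qquad V_{1,3}=0,\qquad V_{2,3}(q)=2|q|^{-\alpha}\qquad(0<\alpha<1/2).\]
Then $v_1^+=v_2^+$ and $|q_1(t)-q_2(t)|\to\infty$ on a non-empty open set of initial conditions. In particular the conclusion of Theorem \ref{thm:binding} fails.
\end{prop}

\pf{Proof}
Let $r:=q_2-q_1>0$, $R:=q_3-q_2>0$ and $k:=\alpha R^{-1-\alpha}$. Then $\ddot r=2r^{-3}-k$, and $E:=\frac12\dot r^2+r^{-2}+kr$ satisfies
\[\dot E=\dot k\,r,\qquad\tfrac d{dt}(r\dot r)=2E-3kr .\]
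Fix a small $\eps>0$ and then a large initial time $t_0$. At time $t_0$ impose the open conditions
\[|R-t_0|<1,\qquad|\dot R-1|<\eps/2,\qquad t_0^{2\alpha}E<\eps/4 .\]
They can be met with $r=\sqrt{t_0}$ and $\dot r=0$, since $\alpha<1/2$.

Consider an interval $[t_0,t_1]$ on which
\begin{equation}\label{boot}
|\dot R-1|\le\eps\qquad\text{and}\qquad t^{2\alpha}E\le\eps .
\end{equation}
There $|R/t-1|\le\eps$, so $\dot k\le-\theta k/t$ with $\theta:=(1+\alpha)\frac{1-\eps}{1+\eps}$. Moreover $|r\dot r|/t\le E\sqrt{2E}/(kt)=\cO(\sqrt\eps\,)E$. So $\tilde E:=E-\theta r\dot r/(3t)$ equals $(1+\cO(\sqrt\eps\,))E$, and
\[\frac{d\tilde E}{dt}\le-\frac{2\theta}{3t}E+\frac\theta{3t^2}\,r\dot r\le-\Big(\frac{2(1+\alpha)}3-\cO(\sqrt\eps\,)\Big)\frac{\tilde E}t\le-2\alpha\,\frac{\tilde E}t .\]
The last step uses $\alpha<1/2$. Thus $t^{2\alpha}\tilde E$ does not increase, and $t^{2\alpha}E\le\eps/2$.

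Next, $\dot R=\dot q_3-\dot Q_{\{1,2\}}-\dot r/2$. The first two terms have derivatives $\cO(t^{-1-\alpha})$, and $|\dot r|\le\sqrt{2E}$. So $\dot R$ changes by $\cO(t_0^{-\alpha})$ on the interval. Both inequalities in \eqref{boot} are therefore strict at $t_1$, and by continuity they hold for all $t\ge t_0$. Hence $E\to0$, which gives $\dot r\to0$ and $r\ge E^{-1/2}\to\infty$.
\eop

\end{document}
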